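\documentclass{article}
\usepackage{amsmath,amssymb}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\bC{{\bf C}}
\def\bP{{\bf P}}
\def\bB{{\bf B}}
\def\O{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\fa{{\mathfrak a}}
\def\fX{{\mathfrak X}}
\def\ra{\rightarrow}
\def\Lie{{\rm Lie}}
\def\Map{{\rm Map}}
\def\End{{\rm End}}
\def\Spec{{\rm Spec}\,}
\def\Spf{{\rm Spf}\,}
\def\syn{{\rm syn}}
\def\Ainf{A_{\rm inf}}
\def\qed{\hfill$\Box$\medskip}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\title{The Artin--Mazur theorem at the residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Fix a complete discrete valuation ring $A$ of mixed characteristic $(0,p)$ with perfect residue field, a uniformizer $\pi$, and a completed algebraic closure $C$ of its fraction field. A {\em semistable pair} $(X,D)$ consists of a proper flat regular $A$-scheme $X$ with reduced special fiber $Y$ and a horizontal divisor $D$, possibly empty, such that $Y+D$ has strict normal crossings. We assume that $X_C$ is connected of dimension $d\geq 1$, and put $U=(X-D)_C$. When $X$ is smooth and $D$ is empty, the theorem of Artin and Mazur (\cite{AM} \S12) gives an equivalence of $\ell$-adic homotopy types
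$$U^{\wedge}_{\ell}\simeq \bar Y^{\wedge}_{\ell}$$
for every prime $\ell\neq p$, where $\bar Y$ is the geometric special fiber. At $p$, the special fiber does not determine even the groups $H^i(U,\Z_p)$ (\cite{BMS1} Remark 2.4). Kim and Hain \cite{KH} showed that the rational information survives. They lifted the Hyodo--Kato isomorphism \cite{HK} to rational homotopy types, and deduced that the log special fiber determines the rational homotopy groups of a simply connected $U$.

We will show that the whole homotopy type is determined by a thickening of $Y$ whose size depends only on the dimension. Call two semistable pairs {\em congruent modulo $p^n$} if their reductions are isomorphic as log schemes over $A/p^n$. Concretely, we ask for an $A$-isomorphism $X/p^n\simeq X'/p^n$ and for isomorphisms over it between the line bundles of the components of $Y+D$ and $Y'+D'$, respecting their canonical sections and the trivializations of $\O(Y)$ and $\O(Y')$ by $\pi$. For smooth schemes without divisors this is just an isomorphism modulo $p^n$. In general it follows from an isomorphism of pairs modulo $p^n\pi$.

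\begin{thm}
Let $(X,D)$ and $(X',D')$ be congruent modulo $p^n$, where either
$$n\geq 2+\frac{4d-2}{p-1}+\log_p(d+1),\qquad\mbox{or}\qquad n=2\ \mbox{ and }\ p>2d^2+d.$$
If $U$ and $U'$ are simply connected, then their profinite \'etale homotopy types are equivalent. Without any assumption on fundamental groups, the suspensions of these homotopy types are equivalent.
\end{thm}

In particular $n=5d$ always suffices. The bound involves neither the ramification of $A$, nor the Betti numbers, nor the order of the torsion in cohomology. We obtain an integral form of \cite{KH} Corollary 2.

\begin{cor}
Suppose that the two pairs in Theorem 1 come from a number field by completion at a prime. For any complex embeddings under which $U$ and $U'$ become simply connected manifolds, these manifolds have isomorphic homotopy groups in all degrees.
\end{cor}

Theorem 1 comes from a statement about arbitrary $U$. Descend $U$ to a countable algebraically closed field and embed this field in $\bC$. The resulting manifold has the homotopy type of a finite complex $K$ of dimension $\leq 2d$, whose profinite completion is the \'etale homotopy type of $U$ \cite{AM}. In the next section we attach to $K$ a simplicial pro-$p$ group $N_c(K)$. It is the minimal model of the loop group of $K$, made nilpotent of class $c$.

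\begin{thm}
Let $c\geq1$ and $m=\lfloor\log_p c\rfloor$, and suppose that
$$c\,(d+1)\,p^{m+1}<(p-1)^2p^{n-2}.\eqno(*)$$
If $(X,D)$ and $(X',D')$ are congruent modulo $p^n$, then there are isomorphisms of simplicial groups $N_c(K)\simeq N_c(K')$ and $N_c(\Sigma K)\simeq N_c(\Sigma K')$.
\end{thm}

\begin{cor}
The graded ring $H^*(U,\Z_p)$, torsion included, is determined up to isomorphism by $(X,D)$ modulo $p^n$ if $n\geq 6+\log_p(d+1)$, or if $n=2$ and $p>2d+3$.
\end{cor}

\begin{cor}
Under $(*)$, the maximal pro-$p$ quotient of $\pi_1(U)$ of nilpotency class $c$ is determined up to isomorphism by $(X,D)$ modulo $p^n$.
\end{cor}

One cannot replace $p^n$ by a power of $\pi$ independent of $A$, since any two smooth lifts of $Y$ become congruent modulo such a power after a ramified base change. Some dependence on $d$ is also necessary.

\begin{thm}
For every $p$ and $n$ there are smooth projective pairs $(X,D)$ and $(X',D')$ over $\Z_p$, congruent modulo $p^n$, such that $U$ and $U'$ are simply connected and their $p$-adic homotopy types are not even stably equivalent.
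\end{thm}

The closest earlier work is that of Hahn, Levy and Senger \cite{HLS}. For smooth $X$ they recover the \'etale cohomology with $\Z/p^r$-coefficients functorially from $X/p^n$, with $n$ depending on $d$ and growing with $r$. For smooth $X$ and $A$ of ramification index $e$, the group $H^i(X_C,\Z_p)$ is determined by the crystalline cohomology of $Y$ when $ie<p-1$ (\cite{FM}, \cite{Min}). The $p$-adic Hodge theory of homotopy types in \cite{KH}, \cite{Ol} and \cite{HW} is rational. Shin \cite{Sh} relates the $p$-adic homotopy type to prismatic cohomology, which depends on the whole formal scheme.

Unlike the isomorphisms of \cite{HLS}, ours cannot be functorial. They would then be Galois equivariant, whereas the canonical lift of an ordinary elliptic curve is a limit of lifts with non-split Tate module. The proof therefore has two steps. The first produces an isomorphism after extending scalars to the ring of integers of a suitable untilt of $C^\flat$, much as the Hyodo--Kato isomorphism appears after extending scalars to the fraction field. The syntomic sheaves carry binomial coefficient operations. These allow us to use them as exponents in nilpotent groups, and they also force the isomorphism to be $p$-adically close to a linear map defined over $\Z_p$. The second step corrects it to an isomorphism over $\Z_p$, by an argument whose radius of validity does not depend on any ranks.

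The use of integer-valued polynomials to model homotopy types goes back to Hall \cite{Ha} and Ekedahl \cite{Ek}. Divisibility of powers of $p$ in Witt vectors, which we use in Lemma 6, also underlies \cite{HLS}. Lemma 7 is a form of the estimate behind Amice's description of locally analytic functions \cite{Am}.

We do not determine the best growth of $n$ with $d$, nor whether Theorem 3 holds with $D$ empty. We also leave open whether a single $n$ works for all $c$ in Corollary 3.

Limits of spaces and complexes are homotopy limits, and large categories are cut off at a suitable cardinal. An object is {\em $r$-connective} if its $\pi_i$ vanishes for $i<r$. Valuations are normalized by $v(p)=1$.

\section{Brief review}

We collect what is needed about nilpotent groups and syntomic cohomology. The lemmas of this section are variants of known results, and we include proofs of the forms that we use.

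Let $N$ be a free nilpotent pro-$p$ group of class $c$ and finite rank, with abelianization $V$. The graded pieces of its lower central series are the components $\Lie^kV$, $k\leq c$, of the free Lie algebra. Lift bases of these to elements $e_i$, of weights $k_i$, listed by increasing weight. Every element of $N$ is uniquely $\prod e_i^{x_i}$ with $x_i\in\Z_p$. We use two classical facts (see \cite{Ha}).

\medskip
(N1) For the product, the inverse, and any continuous homomorphism between such groups, a coordinate of weight $k$ of the output is a $\Z_p$-linear combination of products $\prod\binom{x_i}{a_i}$ in the input coordinates, with $\sum a_ik_i\leq k$. In particular $N(B)$ is defined for every $\Q_p$-algebra $B$.

\medskip
(N2) Let $I$ be the augmentation ideal and $E=E(N)=\Z_p[[N]]/I^{c+1}$. Then ${\rm gr}\,E=\bigoplus_{k\leq c}V^{\otimes k}$, and $E$ has a coproduct with values in $E\otimes E$ modulo filtration $c+1$. The expansions $e_i^{x}=\sum_a\binom xa(e_i-1)^a$ identify $N(B)$ with the group-like elements of $E\otimes B$, and $N$ with the group-like elements of $E$.

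\medskip
A {\em model} is a simplicial pro-$p$ group $N$ which is of this kind in each degree, and for which the normalized chain complex of $V$ is bounded. The normalized complex of each $\Lie^kV$ is then bounded too. A model is {\em minimal} if the normalized complex of $V/p$ has zero differential. A map of minimal models which is a weak equivalence on $V/p$ is an isomorphism.

Represent a finite connected complex $K$ by a finite simplicial set with one vertex, and let $GK$ be Kan's loop group. Its maximal pro-$p$ quotient of class $c$ is a model $\tilde N_c(K)$. Its abelianization is the reduced chain complex of $K$ with $\Z_p$-coefficients, shifted down by one.

\begin{lem}
Every model has a minimal retract, such that the retraction is a weak equivalence on abelianizations.
\end{lem}
{\em Proof.} The Moore complex of $N$ surjects onto that of $V/p$. So if $N$ is not minimal, there is an element $x$ whose faces are all trivial except for $y=d_0x$, with $y\neq0$ in $V/p$. The iterated degeneracies of $x$ and $y$ form, together with $1$, a simplicial subset. By Dold--Kan they are linearly independent in $V/p$, so they are part of a free generating set in each degree. The quotient by the closed normal subgroup they generate is a model, and $V$ has been divided by a non-zero acyclic complex. After finitely many steps we reach a minimal quotient $N'$.

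The map $N\ra N'$ is a homotopy equivalence on $V$, hence on each $\Lie^kV$. It is therefore a trivial fibration. Lift a basis of the normalized complex of $V'/p$ to $N'$. These lifts and their degeneracies freely generate $N'$ in each degree, so a section can be constructed one generator at a time. \qed

We write $N_c(K)$ for a minimal retract of $\tilde N_c(K)$. It is unique up to isomorphism and comes with a map $K\ra BN_c(K)$.

The next lemma is a $p$-local form of Curtis's connectivity theorem \cite{Cu}. Let $h(r)$ be the number of integers $\leq r$ of the form $ap^s$ with $1\leq a<p$ and $s\geq0$.

\begin{lem}
If $V$ is a degreewise free simplicial $\Z_p$-module with $\pi_0V=0$, then $\Lie^rV$ is $h(r)$-connective.
\end{lem}
{\em Proof.} The gaps between successive integers $ap^s$ are non-decreasing, so $h$ is subadditive. We have $h(pj)=h(j)+p-1$, and the gaps beyond $pj$ exceed $j$. Hence $h(aj)\leq h(j)+a-1$ for $a\geq p$.

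Let $M$ be degreewise free and $h(j)$-connective. For $a<p$, $\Lambda^aM$ is a summand of $M^{\otimes a}$. For all $a$, the equivalence $\Lambda^aM\simeq\Gamma^a(M[-1])[a]$ (\cite{Il1} I.4.3.2.1) shows that it is $(h(j)+a-1)$-connective. So $\Lambda^aM$ is always $h(aj)$-connective.

For $r\geq2$ the weight $r$ part of the Chevalley--Eilenberg complex of the free Lie algebra is exact. It is a left resolution of $\Lie^rV$ by sums of terms $\bigotimes_{j<r}\Lambda^{a_j}\Lie^jV$ with $\sum ja_j=r$. By induction these are $h(r)$-connective. \qed

We turn to syntomic cohomology, for which the references are \cite{BMS2}, \cite{BS} and \cite{BL} \S7.4. Let $\Ainf=W(\O_C^\flat)$, let $q=[\epsilon]$ come from a compatible system of primitive $p$-power roots of unity, and put $\mu=q-1$ and $\xi=\varphi(\mu)/\mu$. Thus $\xi\equiv\mu^{p-1}$ modulo $p$. We identify $\Ainf/\xi$ with $\O_C$, and write $(\xi)=(p-[z])$ with $z\in\O_C^\flat$. For a $p$-complete $\O_C$-algebra $S$, let $\Delta_S$ be its prismatic cohomology. After trivializing the twists by means of $\epsilon$,
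$$\Z_p(w)(S)={\rm fib}\,(\varphi_w-1:{\rm Fil}^w\Delta_S\ra\Delta_S),$$
where ${\rm Fil}$ is the Nygaard filtration and $\varphi_w=\varphi/\xi^w$. Put $\F_p(w)=\Z_p(w)/p$.

Let $\cQ$ be the category of quasiregular semiperfectoid $\O_C$-algebras, with the quasisyntomic topology. For $S\in\cQ$, $\Delta_S$ is the initial prism with a map $S\ra\Delta_S/\xi$ (\cite{BS} 7.2, 7.10). The complex $\Z_p(w)(S)$ lies in degrees $0$ and $1$, and its $H^0$ is
$$\cS_w(S)=\{x\in\Delta_S:\varphi(x)=\xi^wx\}.$$
These groups form a graded ring with $\mu\in\cS_1$. It has no $p$-torsion, because $px=0$ implies $\varphi(x)=0$ in a $\delta$-ring. The odd vanishing theorem (\cite{BS} 14.1) says that $H^1$ vanishes locally. Thus $\Z_p(w)$ is the quasisyntomic cohomology of the sheaf $\cS_w$.

Let $\cP$ be the category of rings $R$ such that ${\rm Spa}(R[1/p],R)$ is a strictly totally disconnected perfectoid space over $C$ \cite{Sc2}, and write $|R|$ for this space. Both $R$ and $R/p^n$ belong to $\cQ$. For a topological group $H$, let $\underline H(R)$ be the group of continuous maps $|R|\ra H$.

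Given a functor $F$ from $\cQ$ or $\cP$ to spaces or complexes, and a formal $\O_C$-scheme $Z$, we put
$$F(Z)=\varprojlim_{\Spf S\ra Z}F(S),$$
with $S$ running through the category in question. For a simplicial formal scheme we take a further limit. A sheaf on $\cQ$ is thereby evaluated on the quasisyntomic site of $Z$, and a v-sheaf on $\cP$ on the generic fiber $Z_C$.

The following comparison is of the same kind as \cite{BMS2} Theorem 10.1 and the main theorem of \cite{BM}.

\begin{lem}
Let $Z$ be smooth of relative dimension $\leq d$ over a perfectoid $\O_C$-algebra, and let $w>d$. Then division by $\mu^w$ induces an isomorphism $\Z_p(w)(Z)\simeq R\Gamma(Z_C,\Z_p)$. In particular, $\Z_p(w)(R)=\mu^w\underline{\Z_p}(R)$ for $R\in\cP$ and $w\geq1$.
\end{lem}
{\em Proof.} We may take $Z=\Spf S$ and work modulo $p$. By the \'etale comparison theorem (\cite{BS} 9.1, \cite{BL} \S8.5), the colimit of the $\F_p(w)(S)$ under multiplication by $\mu$ is the $\F_p$-cohomology of $\Spec S[1/p]$, which is that of $Z_C$ (\cite{Hu} \S3.2). We show that the transition maps are isomorphisms for $w>d$.

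The Nygaard filtration of $\Delta=\Delta_S$ is complete, and $\varphi_i$ identifies its $i$-th graded piece with $\tau^{\leq i}(\Delta/\xi)$ (\cite{BS} \S15). So $\varphi_w$ is an isomorphism for $w\geq d$. Then $\Z_p(w)(S)$ is the fiber of $1-\psi_w$ on $\Delta$, where $\psi_w$ is the $\varphi^{-1}$-linear map given by $\varphi_w^{-1}$ followed by ${\rm Fil}^w\Delta\ra\Delta$. We have $\psi_{w+1}=\varphi^{-1}(\xi)\psi_w$. The cone of $\mu:\F_p(w)\ra\F_p(w+1)$ is thus the fiber of $1-\psi$ on $\Delta/(p,\mu)$, where $\psi$ is the composite
$$\Delta/(p,\mu)\xrightarrow{\ \psi_w\ }\Delta/(p,\varphi^{-1}\mu)\xrightarrow{\ \varphi^{-1}(\xi)\ }\Delta/(p,\mu).$$
For $w>d$ the first arrow is a multiple of $\varphi^{-1}(\xi)\in(p,\varphi^{-1}\mu)$. So $\psi=0$. \qed

\begin{lem}
For $R\in\cP$ and $w\geq1$, we have $H^1(\Z_p(w)(R/p^n))=0$.
\end{lem}
{\em Proof.} This is the argument of \cite{BS} \S14. The ring $R/p^n$ is a quotient of $S=R\langle x^{1/p^\infty}\rangle/(x)$ under $x^{i}\mapsto[z^{ni}]$, and $\Delta_S\ra\Delta_{R/p^n}$ is onto. By \cite{BS} \S12.2, $\Delta_S$ has a topological $W(R^\flat)$-basis $b_i=x^{i/p}/[\lfloor i\rfloor]_q!$, for $i\in{\bf N}[1/p]$, and $\varphi(b_i)$ is a unit times $\xi^{\lfloor i\rfloor}b_{pi}$.

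On the closed span of the $b_i$ with $i\geq w+1$, the map $\varphi_w$ is topologically nilpotent, so this span lies in the image of $\varphi_w-1$. For $i<w+1$, every multiple of $b_i$ is the image under $\varphi_w$ of a multiple of $b_{i/p}$. Hence the cokernel of $\varphi_w-1$ is generated by the closed span of the $b_i$ with $i<1$. This span maps into the image of $\Delta_R$ in $\Delta_{R/p^n}$. So the group in question is a quotient of $H^1(\Z_p(w)(R))=0$. \qed

\section{Binomial coefficients}

Throughout this section $c$, $m$, $d$ and $n$ satisfy $(*)$, and $N$ is a model of class $c$. We first show that syntomic classes can serve as exponents in $N$.

\begin{lem}
For $S\in\cQ$, $x\in\cS_w(S)$ and $a\geq1$,
$$x(x-\mu^w)\cdots(x-(a-1)\mu^w)\ \in\ a!\,\cS_{aw}(S).$$
\end{lem}
{\em Proof.} Write $\mu^{(p-1)w}=\xi^w+pu$ with $u\in\Z[q]$, and put $x'=\delta(x)+ux$. Then
$$px'=\mu^{(p-1)w}x-x^p.$$
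Since $\varphi(\delta x)=\delta(\xi^wx)=\xi^{pw}\delta(x)+\delta(\xi^w)\xi^wx$, we have $\varphi(x')-\xi^{pw}x'=\kappa x$ for some $\kappa\in\Z[q]$ independent of $x$ and $S$. Taking $x=\mu^w\in\Ainf$, for which $x'=0$, shows that $\kappa=0$. So the polynomial $\theta(T)=(T-T^p)/p$, made homogeneous by means of $\mu$, carries $\cS_w$ into $\cS_{pw}$.

Let $\theta_j$ be the $j$-th iterate of $\theta$. If $a=\sum a_jp^j$ is the $p$-adic expansion, then $\prod\theta_j(T)^{a_j}$ is integer-valued of degree $a$, with leading coefficient $\pm p^{-v(a!)}$. Hence $\binom Ta$ is a $\Z_{(p)}$-linear combination of such products of degree $\leq a$. Making this identity homogeneous proves the lemma. \qed

In each simplicial degree, let $N^{\syn}(S)$ be the set of tuples $(x_i)$ with $x_i\in\cS_{k_i(d+1)}(S)$. One should think of $(x_i)$ as the element with coordinates $x_i/\mu^{k_i(d+1)}$. By Lemma 5 the formulas of (N1), made homogeneous by means of $\mu$, make sense on these tuples. They define a simplicial group, because the required identities are polynomial and $\bigoplus\cS_w(S)$ has no $p$-torsion. This group has a central filtration with graded pieces $\Lie^kV\otimes\cS_{k(d+1)}(S)$. For $R\in\cP$ we have $N^{\syn}(R)=\underline N(R)$.

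Let $\bB N^{\syn}$ be the sheaf of spaces on $\cQ$ associated with $S\mapsto BN^{\syn}(S)$. Sheafification preserves homotopy fibers. So, by odd vanishing, $\bB N^{\syn}$ is obtained from a point by taking, for $k=1,\dots,c$, the fiber of a map to
\begin{equation}\label{layers}
\Omega^\infty\big(\Lie^kV[2]\otimes\Z_p(k(d+1))\big).
\end{equation}
Lemmas 3 and 4 then show that
\begin{equation}\label{naive}
\bB N^{\syn}(S)\simeq BN^{\syn}(S)\quad\mbox{for $S=R$ and $S=R/p^n$, }R\in\cP.
\end{equation}

The ring $R/p^n$ has empty generic fiber, so there is no \'etale realization of $N^{\syn}(R/p^n)$. We will evaluate at another untilt instead. By $(*)$ we can choose $\sigma$, not a power of $p$, with $1/\sigma\in\Z[1/p]$ and
$$\frac{p^{2-n}}{p-1}<\sigma<\frac{p-1}{c(d+1)p^{m+1}}.$$
Put $t=z^{1/\sigma}$ and $R^\sharp=W(R^\flat)/(p-[t])$. For $R=\O_C$ this is the ring of integers $\O^\sharp$ of a complete algebraically closed extension $C^\sharp$ of $\Q_p$. There $v([z])=\sigma<1$, so $v(\xi)=\sigma$ and $v(\mu)=\sigma/(p-1)$. Hence
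\begin{equation}\label{small}
v(\mu^w)<p^{-m-1}\quad\mbox{for }w\leq c(d+1).
\end{equation}

\begin{lem}
For $R\in\cP$, the quotient map $\Delta_R=W(R^\flat)\ra R^\sharp$ extends naturally to a ring homomorphism $\Delta_{R/p^n}\ra R^\sharp$, written $x\mapsto x^\sharp$.
\end{lem}
{\em Proof.} The quotient map lifts to a map of $\delta$-rings $W(R^\flat)\ra W(R^\sharp)$. If $y\in\O^\sharp$ is the image of $[z]$, the ghost components of $p-[z]$ are the non-zero constants $p-y^{p^k}$. Thus $(W(R^\sharp),\xi)$ is a prism. By the universal property of $\Delta_{R/p^n}$, it is enough to show that $p-[z]$ divides $p^n$ in $W(\O^\sharp)$.

The quotient should have ghost components $p^{n-1}+g_k$, where
$$g_k=\frac{p^{n-1}y^{p^k}}{p-y^{p^k}},\qquad v(g_k)=n-1+\max(0,p^k\sigma-1).$$
We claim that $v(g_k)\geq k+\frac1{p-1}$. This is clear for $k\leq n-2$. For $k=n-1+j$ it follows from $p^k\sigma>p^{j+1}/(p-1)\geq j+1+\frac1{p-1}$. Now solve $p^ku_k=g_k-\sum_{j<k}p^ju_j^{p^{k-j}}$ recursively. Since $j+p^{k-j}/(p-1)\geq k+\frac1{p-1}$, induction gives $v(u_k)\geq\frac1{p-1}$. So the $g_k$ are the ghost components of a Witt vector. \qed

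\begin{lem}
Let $g$ lie in a valued field extending $\Q_p$. Suppose that $v\binom ga\geq-a\tau$ for all $a$, where $\tau<p^{-m-1}$. Then $v(g-b)>m+\frac1{p-1}$ for some integer $b$.
\end{lem}
{\em Proof.} Suppose not, and take $a=p^j$ with $j>m$. For $0\leq i\leq m$, the integers $b\in[0,a)$ with $v(g-b)>i$ are congruent modulo $p^{i+1}$, so there are at most $p^{j-i-1}$ of them. Therefore
$$v\binom ga\leq\sum_{i<m}p^{j-i-1}+\frac{p^{j-m-1}}{p-1}-\frac{p^j-1}{p-1}=\frac1{p-1}-ap^{-m-1}.$$
For large $j$ this contradicts the hypothesis. \qed

Let $\fa\subset\O^\sharp$ be the ideal of elements of valuation $>\frac1{p-1}$. For $R\in\cP$, define $N^\sharp(R)$ to be the simplicial group of those group-like elements of $E\otimes R^\sharp$ which are congruent modulo $\fa$ to an element of $\underline N(R)$. Reduction modulo $I^2$ and the maximal ideal of $\O^\sharp$ gives a homomorphism
$$\rho:N^\sharp(R)\ra\underline{V/p}(R).$$

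\begin{prop}
For $R\in\cP$, sending $(x_i)$ to the element with coordinates $x_i^\sharp/\mu^{k_i(d+1)}$ defines a natural homomorphism of simplicial groups
$$N^{\syn}(R/p^n)\ra N^\sharp(R).$$
Its composite with $\underline N(R)=N^{\syn}(R)\ra N^{\syn}(R/p^n)$ is the inclusion.
\end{prop}
{\em Proof.} The formula gives a homomorphism to $N(R^\sharp[1/p])$ with the stated composite. We must show that it lands in $N^\sharp(R)$.

Let $x\in\cS_w(R/p^n)$ with $w\leq c(d+1)$, and put $g=x^\sharp/\mu^w$. By Lemma 5, $\mu^{aw}\binom ga\in R^\sharp$ for all $a$. By (\ref{small}), Lemma 7 applies to $g$ at every point of the Berkovich spectrum of $R^\sharp[1/p]$. The open sets $\{v(g-b)>m+\frac1{p-1}\}$, $b\in\Z$, thus cover this compact space, and any two are equal or disjoint. It follows that $g=b+\eta$, with $b$ a locally constant integer-valued function and $\eta\in p^m\fa R^\sharp$.

For $1\leq a\leq c$ we have $v(a)\leq m$, so
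$$\binom\eta a=\frac\eta a\prod_{0<j<a}\Big(\frac\eta j-1\Big)\in\fa R^\sharp.$$
By Vandermonde's identity, $\binom ga\equiv\binom ba$ modulo $\fa$ for $a\leq c$. The assertion now follows from the expansions in (N2). \qed

The last lemma of this section is the one that brings us back from $\O^\sharp$ to $\Z_p$. It assumes nothing about integral models of the group $G$.

\begin{lem}
Let $M$ be a finite free $\Z_p$-module, and let $J\subset GL(M)_{\Q_p}$ be a closed subscheme which is a torsor under right translation by an algebraic subgroup $G$. If $J$ has a point in $1+\End(M)\otimes\fa$, then it has a point in $1+p\End(M)$.
\end{lem}
{\em Proof.} Let $\mathfrak g$ be the Lie algebra of $G$. Choose a complement $\mathfrak n$ such that $\End(M)$ is the direct sum of its intersections with $\mathfrak n$ and $\mathfrak g$. Fix $r<|p|^{1/(p-1)}$ such that the given point is within distance $r$ of $1$.

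Let $B$ be a commutative Banach $\Q_p$-algebra, and consider the ball of radius $r$ in $\End(M)\otimes B=(\mathfrak n\oplus\mathfrak g)\otimes B$. The map
$$(x,y)\mapsto\exp(x)\exp(y)-1$$
differs from $x+y$ by a strict contraction, so it is a bijection of this ball. Moreover, for any $y$ in the ball, $\exp(y)\in G(B)$ if and only if $y\in\mathfrak g\otimes B$. Indeed, for $f$ in the ideal of $G$, the function $f(\exp(sy))$ is a convergent power series in $s\in\Z_p$. If $\exp(y)\in G(B)$ it vanishes on $\Z$, hence identically, and so $df(y)=0$. If $y\in\mathfrak g\otimes B$ all its Taylor coefficients vanish.

These two facts show that $J(B)$ contains at most one element $\exp(x)$ with $x\in\mathfrak n\otimes B$ and $|x|\leq r$, and that for $B=C^\sharp$ there is such an $x$. Uniqueness for $B=C^\sharp\widehat\otimes_{\Q_p}C^\sharp$ gives $x\otimes1=1\otimes x$. Apply to the first factor a continuous $\Q_p$-linear form taking $1$ to $1$. We find that $x\in\mathfrak n$, and $\exp(x)$ is the required point. \qed

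\section{Proof of theorems}

We begin by replacing the pair by a simplicial formal scheme to which Lemma 3 applies. If $X$ is smooth and $D$ is empty, it will be just the completion of $X_{\O_C}$.

Let $Y_1,\dots,Y_a$ and $D_1,\dots,D_b$ be the components of $Y$ and $D$. Let $P\ra X$ be the scheme of trivializations of all the $\O(Y_i)$ and $\O(D_j)$ compatible with the given trivialization of $\O(Y)$. It is a torsor under $T=\ker({\bf G}_m^a\ra{\bf G}_m)\times{\bf G}_m^b$. The canonical sections define an equivariant map
$$P\ra M=\Spec A[x_1,\dots,x_a,y_1,\dots,y_b]/(x_1\cdots x_a-\pi),$$
which is smooth of relative dimension $d$ because the pair is semistable.

Choose compatible $p$-power roots of $\pi$ in $\O_C$. Let $M_\infty$ be the formal $\O_C$-scheme obtained from $M$ by adjoining all $p$-power roots of the $x_i$ and $y_j$, subject to $(x_1\cdots x_a)^{1/p^s}=\pi^{1/p^s}$. Let $T_\infty$ be the limit of the formal torus $\hat T_{\O_C}$ under $p$-th powers. Both are formal spectra of perfectoid rings, and $T_\infty$ acts on $Z=P\times_MM_\infty$. Let
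$$Z_\bullet=T_\infty^\bullet\times Z$$
be the bar construction of this action. Each $Z_i$ is quasi-compact, separated, and smooth of relative dimension $d$ over the perfectoid base $T_\infty^i\times M_\infty$. A congruence modulo $p^n$ induces an isomorphism $Z_\bullet/p^n\simeq Z'_\bullet/p^n$ over these bases.

Call a discrete simplicial group {\em bounded} if it has a finite central filtration whose graded pieces are simplicial $\F_p$-vector spaces, of any dimension, with bounded normalized complexes.

\begin{lem}
{\rm (a)} For bounded $H$, there is an equivalence $B\underline H(Z_\bullet)\simeq\Map(K,BH)$, natural in $H$.

{\rm (b)} The map from the constant sheaf $\fa/p^j\fa$ to the sheaf $R\mapsto\fa R^\sharp/p^j\fa R^\sharp$ induces an isomorphism on the cohomology of $Z_\bullet$.
\end{lem}
{\em Proof.} The simplicial diamond $Z_{\bullet,C}$ presents the v-stack $\fX=[Z_C/T_{\infty,C}]$. Let $f:\fX\ra X_C^{\rm an}$ be the projection. Work on the generic fiber of an open formal subscheme over which $P$ is trivial. There $\fX$ is the quotient by $\Pi=\Z_p(1)^{\dim T}$ of the limit of the finite covers $f_s$ obtained by extracting $p^s$-th roots of $x_1,\dots,x_{a-1},y_1,\dots,y_b$. So $f$ is an isomorphism over $U^{\rm an}$. By continuity of cohomology (\cite{Sc2} \S14), we have on the \'etale site
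$$Rf_*F=R\Gamma_{\rm cont}(\Pi,\varinjlim f_{s*}F)$$
for $F=\F_p$, and in the almost sense for $F=\O^+/p$. Since $f_s$ is finite, $f_{s*}(\O^+/p)=f_{s*}\F_p\otimes\O^+/p$, as one sees on stalks. Hence $Rf_*(\O^+/p)$ is almost isomorphic to $Rf_*\F_p\otimes\O^+/p$.

At a geometric point lying on exactly $r$ of the $D_j$, the group $\Pi$ acts transitively on the fiber of the tower, with stabilizer $\Z_p(1)^r$. The cohomology of the stalk of $Rf_*\F_p$ is therefore the exterior algebra on the Kummer classes of the corresponding $y_j$. The same is true of $R\iota_*\F_p$ for the inclusion $\iota:U\ra X_C$, and $R\iota_*$ commutes with analytification (\cite{Hu} 3.8.1). Thus $Rf_*\F_p=(R\iota_*\F_p)^{\rm an}$.

Consequently $U^{\rm an}\ra\fX$ and $U^{\rm an}\ra U$ induce isomorphisms on $\F_p$-cohomology, as do the usual morphisms of topoi relating $U$ to $K$. Induction along the central filtration proves (a) when $H$ is finite in each degree. A general $H$ is the filtered union of such subgroups, and their classifying spaces are uniformly truncated. Both sides of (a) commute with this union, since $K$ is finite and the $Z_{i,C}$ are quasi-compact and quasi-separated.

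The primitive comparison theorem for constructible sheaves on a proper scheme (\cite{Sc1} 3.13), applied to $R\iota_*\F_p$, shows that
$$R\Gamma(\fX,\F_p)\otimes\O_C/p\ra R\Gamma(\fX,\O^+/p)$$
is an almost isomorphism. We have $R/p=R^\flat/z$ and $R^\sharp/p=R^\flat/t$. By Frobenius and d\'evissage, the same statement holds for the sheaf $R\mapsto R^\sharp/p$, which is almost acyclic on $\cP$ (\cite{Sc2} 8.8). Tensoring with $\fa$ commutes with cohomology and turns almost isomorphisms into isomorphisms. This proves (b) for $j=1$, and hence for all $j$. \qed

From now on the two pairs are congruent modulo $p^n$. In the next proposition and in the proof of Theorem 2, $(*)$ holds. We let $(L,L')$ denote either $(K,K')$ or $(\Sigma K,\Sigma K')$.

\begin{prop}
Let $N$ be a model of class $c$, and put $H=N^\sharp(\O_C)$. There are a map
$$\tau:\Map(L,BN)\ra\Map(L',BH)$$
and an isomorphism $\alpha:H^*(L,\F_p)\ra H^*(L',\F_p)$ with the following property. For every $u:L\ra BN$, the isomorphism $\alpha$ carries the cohomology class of $L\ra BN\ra B(V/p)$ to that of $B\rho\circ\tau(u):L'\ra B(V/p)$.
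\end{prop}
{\em Proof.} First let $L=K$. We define $\tau$ as a composite
$$\Map(K,BN)\simeq B\underline N(Z_\bullet)\stackrel{\sim}{\longleftarrow}\bB N^{\syn}(Z_\bullet)\longrightarrow BN^\sharp(Z'_\bullet)\simeq\Map(K',BH).$$
The first equivalence is Lemma 9(a), applied to the images of $N$ in $(E/p^j)^\times$ and passed to the limit. The second map is restriction from $\cQ$ to $\cP$. By Lemma 3 it is an equivalence on each layer (\ref{layers}), so it is an equivalence.

The congruence enters in the third map. A point $\Spf R\ra Z'_i$ with $R\in\cP$ gives a point
$$\Spec R/p^n\ra Z'_i/p^n\simeq Z_i/p^n\subset Z_i.$$
We restrict to this point, and then apply (\ref{naive}) and Proposition 1:
$$\bB N^{\syn}(Z_i)\ra\bB N^{\syn}(R/p^n)\simeq BN^{\syn}(R/p^n)\ra BN^\sharp(R).$$
This is functorial in the point and in $i$, so it passes to the limit.

For the last equivalence, let $\mathfrak l\subset E$ be the saturated submodule of primitive elements, and let $\Gamma_j(R)\subset N^\sharp(R)$ be the normal subgroup of elements congruent to $1$ modulo $p^j\fa$. The exponential and logarithm converge on $\fa$, so $\Gamma_j(R)=\exp(\mathfrak l\otimes p^j\fa R^\sharp)$ and $N^\sharp=\varprojlim N^\sharp/\Gamma_j$. The quotient $N^\sharp/\Gamma_0$ is constant, with value a degreewise finite quotient of $N$. The powers of $I$ give a filtration of $\Gamma_0/\Gamma_j$ whose graded pieces are
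$$(\mathfrak l\cap I^k/\mathfrak l\cap I^{k+1})\otimes\fa R^\sharp/p^j\fa R^\sharp,$$
and $N^\sharp$ acts trivially on them. The first factor is a simplicial submodule of $\Lie^kV$. So $H_j=H/\Gamma_j(\O_C)$ is bounded. By Lemma 9(b) and induction along this filtration, $\underline{H_j}\ra N^\sharp/\Gamma_j$ induces an equivalence
$$B\underline{H_j}(Z'_\bullet)\simeq B(N^\sharp/\Gamma_j)(Z'_\bullet).$$
Now apply Lemma 9(a) and pass to the limit over $j$. This defines $\tau$.

Next we construct $\alpha$. The composite of Proposition 1 with $\rho$ involves only the coordinates of weight one. On each of them it is the additive map
$$\F_p(d+1)(R/p^n)=\cS_{d+1}(R/p^n)/p\ra\underline{\F_p}(R)$$
which reduces $x^\sharp/\mu^{d+1}$ modulo the maximal ideal of $\O^\sharp$. Let $W\subset Z_i$ be open, and let $W'\subset Z'_i$ have the same reduction. The construction above gives a map
$$\alpha_W:R\Gamma(W_C,\F_p)\simeq\F_p(d+1)(W)\ra R\Gamma(W'_C,\F_p).$$
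It depends only on $W$, $W'$ and the identification of their reductions, and it is functorial in these data. Let $\alpha$ be the limit of the $\alpha_{Z_i}$. By construction it is compatible with $\tau$ as stated.

If $W$ is affine, smoothness allows us to lift the identification modulo $p^n$ to an isomorphism $W\simeq W'$. Under this isomorphism $\alpha_W$ is the identity, by the last assertion of Proposition 1. Zariski descent now shows that each $\alpha_{Z_i}$ is an isomorphism, and so is $\alpha$.

Finally, the same constructions apply with $\Spf\O_C$ in place of both $Z_\bullet$ and $Z'_\bullet$. There they give the inclusion $BN\ra BH$ and the identity of $\F_p$. Thus $\tau$ and $\alpha$ are compatible with pull-back from a point. Since
$$\Map(\Sigma K,BN)=BN\times_{\Map(K,BN)}BN,$$
and similarly for $K'$ and for cochains, the case of suspensions follows by taking fiber products. \qed

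{\em Proof of Theorem 2.} Put $N=N_c(L)$, $N'=N_c(L')$, $E=E(N)$ and $E'=E(N')$. Apply Proposition 2 to the canonical map $L\ra BN$. The resulting map $L'\ra BH$ is adjoint to a homomorphism of simplicial groups $GL'\ra H$. Its values are group-like elements of $E\otimes\O^\sharp$, so it extends linearly to $E(\tilde N_c(L'))$. Restricting to the retract $E'$, we get a simplicial map
$$\Phi:E'\otimes\O^\sharp\ra E\otimes\O^\sharp$$
which respects units, augmentations, products and coproducts. By the definition of $H$, in each degree $\Phi$ is congruent modulo $\fa$ to some $\Z_p$-linear map $\Phi_0:E'\ra E$.

Modulo the maximal ideal, $\Phi$ induces on $I/I^2$ a map $V'/p\ra V/p$. By Proposition 2, its effect on homotopy groups is the transpose of $\alpha$. Since both models are minimal, it is an isomorphism. By (N2), $\Phi$ and $\Phi_0$ are then invertible in each degree.

Fix $s$, and let $M=\bigoplus_{i\leq s}E'_i$. Use $\Phi_0$ to identify $M$ with $\bigoplus_{i\leq s}E_i$. Let $J\subset GL(M)_{\Q_p}$ be the scheme of isomorphisms from $E'$ to $E$ in degrees $\leq s$ that respect the degree, the simplicial operators, and the four structures above. It is a torsor under the group of automorphisms of these structures on $E'$, and $\Phi$ is a point of $J$ in $1+\End(M)\otimes\fa$. Lemma 8 provides such an isomorphism over $\Z_p$.

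The sets of these isomorphisms over $\Z_p$ are compact and non-empty, so their inverse limit over $s$ is non-empty. We obtain an isomorphism $E'\simeq E$ in all degrees. Passing to group-like elements gives $N'\simeq N$. \qed

{\em Proof of Theorem 1.} Let $c$ be the least integer with $h(c+1)\geq2d$. Then $h(c)=2d-1$, so $m\leq(2d-2)/(p-1)$. Since $c<p^{m+1}$ and $p-1\geq p^{1-1/(p-1)}$, condition $(*)$ holds as soon as
$$n\geq2m+2+\frac2{p-1}+\log_p(d+1).$$
This covers the first case of the theorem. If $p>2d^2+d$, then $c=2d-1$, $m=0$ and $c(d+1)\leq p-2$, so $(*)$ holds with $n=2$.

Take $L=K$ in the simply connected case and $L=\Sigma K$ in general. Then $H_1(L,\Z_p)=0$ and $\dim L'\leq2d+1$. Let $V$ now be the abelianization of $\tilde N_c(L)$. Theorem 2 gives a map
$$L'\ra BN_c(L')\simeq BN_c(L)\ra B\tilde N_c(L).$$
Its composite with the projection to $B(V/p)$ induces an isomorphism from $\tilde H_*(L',\F_p)$ to $\pi_*B(V/p)=\tilde H_*(L,\F_p)$.

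For $r>c$, the obstructions to lifting a map from $B\tilde N_{r-1}(L)$ to $B\tilde N_r(L)$ lie in the groups $H^{i+2}(L',\pi_i\Lie^rV)$. These vanish by Lemma 2, since $h(r)\geq2d$. So our map lifts to $\varprojlim B\tilde N_r(L)$. This limit is the Bousfield--Kan $p$-completion $L^\wedge_p$, and $L\ra L^\wedge_p$ is an isomorphism on $\F_p$-homology because $H_1(L,\F_p)=0$ (\cite{BK} IV.4.1, VII.3.2). Composing with the projection to $B(V/p)$ shows that $L'\ra L_p^\wedge$ is also an isomorphism on $\F_p$-homology. Hence $L$ and $L'$ have equivalent pro-$p$ completions.

For $\ell\neq p$ the corresponding statement is known. Both $U$ and the log geometric special fiber map to the Kummer \'etale topos of $X$ over the integral closure of $A$ in $C$. These maps are isomorphisms on $\F_\ell$-cohomology, by log purity and proper base change (\cite{Il2} \S\S6--8). So the pro-$\ell$ completions of $K$ and $K'$ agree, and so do those of their suspensions. A simply connected profinite homotopy type is the product of its pro-$\ell$ completions over all primes, and the theorem follows. \qed

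{\em Proof of Corollary 1.} The homotopy groups of a simply connected finite complex are finitely generated abelian groups, and their profinite completions are the homotopy groups of its profinite completion \cite{AM}. A finitely generated abelian group is determined by its profinite completion. \qed

{\em Proof of Corollary 2.} The hypotheses imply $(*)$ for $c=2$. For $N=N_2(K)$, the sequence $0\ra V\otimes V\ra I/I^3\ra V\ra0$ gives a map $\partial:V\ra V\otimes V[1]$ in the derived category. The identity
$$(gg'-1)-(g-1)-(g'-1)=(g-1)(g'-1)$$
says that the tautological class $u\in H^1(BN,V)$ satisfies $u\cup u=\pm\partial u$, with a universal sign. On $K$, the class $u$ identifies $V[1]$ with the reduced chain complex. So $\pm\partial$ is the reduced diagonal, and $N_2(K)$ determines the ring $H^*(K,\Z_p)=H^*(U,\Z_p)$. \qed

{\em Proof of Corollary 3.} The group in question is $\pi_0N_c(K)$. \qed

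\section{An example}

We prove Theorem 3. Let $B=\Z\times_{\Z/p^n}\Z$. The two projections to $\Z$ turn any object over $B$ into two objects that are congruent modulo $p^n$. We write $KU$ for complex topological $K$-theory.

\begin{lem}
There are a finite connected simplicial complex $Q$ and a representation $\pi_1Q\ra GL_r(B)$ whose two associated flat complex vector bundles $F$ and $F'$ satisfy $[F']=r$ in $KU^0(Q)$ and $[F]\neq r$ in $KU^0(Q)/p$.
\end{lem}
{\em Proof.} By \cite{BCM} Theorem 1.1, the $K(1)$-local algebraic $K$-theory of a ring is unchanged by inverting $p$. Here $B[1/p]=\Z[1/p]\times\Z[1/p]$. Modulo $p$, $K(1)$-localization amounts to inverting the Adams self-map $v$ (\cite{Ma}, \cite{Mi}). So for large $j$, the class $v^j\cdot(1,0)$ comes from a group $K_{2k}(B;\Z/p)$. Its two images in $\pi_{2k}(KU/p)=\Z/p$ are non-zero and zero respectively.

This class is a map from the Moore space $M=S^{2k-1}\cup_pe^{2k}$ to $BGL(B)^+$. Let $\tilde M\ra M$ be the pull-back of the acyclic map $BGL(B)\ra BGL(B)^+$. It is a stable equivalence. As $M$ is finite, the stable inverse factors through a finite connected subcomplex $Q\subset\tilde M$. Then $KU^0(M)\ra KU^0(Q)$ is split injective, and the map $Q\ra BGL(B)$ gives the representation. \qed

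{\em Proof of Theorem 3.} Number the vertices of $Q$ from $0$ to $s$, and let $S\subset\bP^s$ be the union of the coordinate subspaces spanned by the simplices of $Q$. The covering of $S$ by the sets $\{x_i\neq0\}$ has nerve $Q$. So the representation defines a vector bundle $\mathcal F$ on $S_B$ with constant transition matrices. The non-negative real points of $S$ form a copy of $Q$, which is a retract of $S(\bC)$. The two bundles on $S(\bC)$ given by $\mathcal F$ are the pull-backs of $F$ and $F'$, and $\O(1)$ is trivial on $Q$.

For large $a$ the bundle $\mathcal F(a)$ is generated by global sections. It defines a map from $S_B$ to a Grassmannian ${\rm Gr}$, which we may take to have dimension at least $2$. The graph of this map embeds $S_B$ in $G_B$, where $G=\bP^s\times{\rm Gr}$. Blow up the images of the coordinate subspaces of $S$ in order of increasing dimension. Locally the map to ${\rm Gr}$ extends to an open subset of $\bP^s_B$, so locally the graph is a union of coordinate subspaces of an affine space. The blow-up is therefore smooth and projective over $B$, commutes with base change, and has an exceptional divisor with relative strict normal crossings.

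The two projections give pairs over $\Z$, and hence over $\Z_p$, which are congruent modulo $p^n$. Their open parts are $U=G-i(S)$ and $U'=G-i'(S)$ for two embeddings $i,i'$. They are simply connected, since $S$ has codimension at least $2$.

Now pass to complex points. Duality on the complex manifold $G$ gives $KU_0(U;\Z/p)\simeq KU^0(G,i(S);\Z/p)$. As $G$ has only even cells, this group has order
$$|KU^{-1}(S;\Z/p)|\cdot|\ker(i^*:KU^0(G)/p\ra KU^0(S)/p)|,$$
and likewise for $U'$. The ring $KU^0(G)$ is generated by $\O(1)$ and the exterior powers of the tautological quotient bundle. Since $[F']=r$, the image of $i'^*$ is the subring generated by $\O(1)$. The image of $i^*$ contains this subring and also $[F]$. Restriction to $Q$ shows that $[F]$ is not in the subring. So the two kernels have different orders, and the groups $KU_0(U;\Z/p)$ and $KU_0(U';\Z/p)$ are not isomorphic. These groups are invariants of the $p$-adic stable homotopy type. \qed

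\end{document}
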